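\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\MMSE}{\mathsf{MMSE}}
\newcommand{\Corr}{\mathsf{Corr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}

\title{Low-Degree Polynomials Do Not Capture Efficient Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds on the mean squared error of low-degree polynomials are a standard form of evidence that an estimation problem is hard. Failure at degree $n^c$ is taken to indicate that time $\exp(n^{c-o(1)})$ is needed. We show that this inference fails in the spiked Wigner model, with Gaussian noise and an i.i.d.\ prior that does not depend on $n$. For suitable spike-and-slab priors and a wide interval of signal-to-noise ratios, no polynomial of degree $n^{1-\varepsilon}$ improves asymptotically on the estimator zero, while iterated thresholding recovers the spike almost perfectly in time linear in the size of the input. We also give a block model, with a slowly growing number of communities, in which low-degree polynomials misplace the computational threshold by a polynomial factor: they predict the hard phase of the planted submatrix problem, and all of that phase is easy. Both models are permutation invariant, and both algorithms tolerate further noise and use no algebraic structure. The lower bounds extend from polynomials to sums of arbitrary functions of small principal submatrices. They follow from a general inequality that turns any rule for exploring a graph into a lower bound for estimation.
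\end{abstract}

\section{Introduction}

In many high-dimensional inference problems, the known efficient algorithms need a much stronger signal than exhaustive search does. A widely used way to argue that such a gap is inherent is to prove that polynomials of low degree fail. This method began with hypothesis testing \cite{BHK,HS,HKP,Hop}. Schramm and Wein \cite{SW} brought it to estimation. For an observation $Y$ and a scalar target $x$, they studied
\[
\MMSE_{\le D}:=\inf_{\deg f\le D}\EE\,(f(Y)-x)^2 .
\]
Their main example was the planted submatrix problem $Y=\lambda vv^\top+W$, where $v$ is i.i.d.\ $\mathrm{Bernoulli}(\rho)$ and $W$ is Gaussian. They showed that if $\lambda=n^{-a}$ and $\rho=n^{-b}$ with $a>\max\{0,1/2-b\}$, then polynomials of degree $n^{\Omega(1)}$ are essentially no better than constants. Exhaustive search succeeds whenever $a<(1-b)/2$.

The computational content of such a theorem rests on a heuristic: in natural problems, polynomials of degree $D$ should do at least as well as algorithms with running time $\exp(D/\mathrm{polylog}\,n)$. See \cite[Hypothesis~2.1.5]{Hop} and the survey \cite{Wein}. The word ``natural'' has no formal definition. It is usually taken to include models with independent latent variables, independent noise and permutation symmetry. The basic example is the \emph{spiked Wigner model}
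\begin{equation}\label{eq:wigner}
Y=\frac{\lambda}{\sqrt n}\,vv^\top+W,\qquad v_1,\dots,v_n\ \text{i.i.d.\ from }\pi ,
\end{equation}
where $\lambda$ and the prior $\pi$ are fixed as $n\to\infty$. In this model, low-degree lower bounds have been shown to match the error of approximate message passing (AMP) \cite{MW,Li,FJSW}. The most recent ones reach degree $o(n)$, and are interpreted as evidence that doing better takes time $\exp(n^{1-o(1)})$.

This paper asks whether the heuristic is correct for such models.

\subsection{Our Contributions}

The heuristic is false in the model \eqref{eq:wigner}. Our priors are symmetric with variance $1$, so we take the target to be $x=v_1v_2$. The estimator $0$ then has error $1$.

\begin{theorem}[Special case of Theorem~\ref{thm:wigner}]\label{thm:intro1}
For every $\varepsilon\in(0,1/2)$ there is a symmetric prior $\pi$ of variance $1$, not depending on $n$, such that for every fixed $\lambda\in[\varepsilon,1-\varepsilon]$:
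\begin{enumerate}
\item[(i)] $\MMSE_{\le n^{1-\varepsilon}}=1-o(1)$.
\item[(ii)] An algorithm using $O(n^2)$ arithmetic operations has mean squared error at most $\varepsilon+o(1)$.
\end{enumerate}
\end{theorem}

Thus the heuristic predicts nearly exponential time for a problem that can be solved in linear time. The prior is a point mass at zero mixed with a distribution whose tail exponent is $4$. The algorithm is a version of the truncated power method for sparse PCA, run for $O(\log n)$ rounds.

One might hope that the heuristic survives for bounded priors, or that it at least gives the right power of $n$ in the threshold. Our second example refutes both. Plant $L$ disjoint communities of density $\rho$, and raise by $\lambda$ the mean of every entry between consecutive communities. Also raise by $\lambda$ the rows and columns of the first community. We call this the \emph{planted chain}. The target is the indicator that vertex $1$ belongs to some community.

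\begin{theorem}[Special case of Theorem~\ref{thm:chain}]\label{thm:intro2}
Consider the planted chain with $L=\lceil\log^2n\rceil$, $\lambda=n^{-a}$ and $\rho=n^{-b}$, where $0<b<1$ and
\[
\max\{0,\,1/2-b\}<a<(1-b)/2 .
\]
\begin{enumerate}
\item[(i)] $\MMSE_{\le n^{2a}/2}=(1-o(1))\,\EE[x^2]$.
\item[(ii)] An algorithm using $O(n^2)$ arithmetic operations recovers every community exactly, with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

This range of $(a,b)$ is the whole conjectured hard phase of the planted submatrix problem. The same theorem holds for an ordinary stochastic block model.

\subsubsection{Implications for the low-degree framework}

A lower bound on $\MMSE_{\le D}$ does not by itself exclude simple iterative algorithms, even when $D=n^{0.99}$. The usual argument that polynomials simulate message passing replaces each nonlinearity by a polynomial, and so spends degree exponential in the number of rounds. We show that this cost cannot be avoided in general, by that simulation or by any other polynomial.

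Our results have two limits. They give no new algorithm for the ordinary planted submatrix problem. They also do not bear on the low-degree conjecture for testing against an i.i.d.\ null distribution, since that test is easy in both of our models.

\subsection{Prior Work}

Several failures of low-degree predictions are known. To our knowledge, ours are the first to combine the following features:
\begin{itemize}
\item The model is a permutation-invariant low-rank signal, with i.i.d.\ latent variables, in Gaussian noise.
\item The algorithm runs in polynomial time, while the lower bound holds at degree $n^{\Omega(1)}$.
\end{itemize}

\subsubsection{Counterexamples for detection}

Gaussian elimination and lattice reduction \cite{ZSWB,DK} beat low-degree polynomials on problems with almost no noise. Holmgren and Wein \cite{HW} used error-correcting codes to show that the conjecture of \cite{Hop} needs symmetry and a suitable form of noise. Buhai, Hsieh, Jain and Kothari \cite{BHJK} disproved its quasi-polynomial-time form, and Mao \cite{Mao} disproved its polynomial-time form. These works design a planted distribution so that an algebraic algorithm can recognize it. Jia and Vijayaraghavan \cite{JV} found a failure of a different kind in robust subspace recovery. Polynomials can also be suboptimal when the entries of $Y$ should first be passed through a nonlinear function. Kunisky's functions of low coordinate degree \cite{Kun} repair this defect, and our lower bounds cover them.

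\subsubsection{Reconstruction on trees}

The closest precedent is the work of Koehler and Mossel \cite{KM}, extended by Huang and Mossel \cite{HM}. For some broadcast processes on a tree with $N$ leaves, the root can be estimated efficiently, but not by polynomials of degree $N^c$. As in our examples, the obstacle is a long composition of nonlinear steps. There, however, the hierarchy is a known tree, and the model lacks the symmetry usually required of problems in the scope of the heuristic. In \eqref{eq:wigner} all coordinates are exchangeable, and the hierarchy arises from the magnitudes of the hidden entries.

\subsubsection{Low-degree lower bounds for estimation}

Schramm and Wein \cite{SW} bounded the correlation of a polynomial with $x$ by a sum of squared cumulants. Sohn and Wein \cite{SoW} obtained sharp thresholds by constructing dual certificates in the underlying independent variables. Our general bound is a certificate of this type, and its new ingredient is a stopping rule. We also condition on side information, a device used in \cite{EGV,Li}.

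For \eqref{eq:wigner}, Montanari and Wein \cite{MW} proved that constant-degree polynomials cannot beat AMP. Li \cite{Li} reached degree $o(n^{1/60})$ for sub-Gaussian priors with nonzero mean, and Fu, Jones, Sohn and Wein \cite{FJSW} reached degree $o(n)$ under a stability condition. Our results concern the opposite comparison: they show that an iterative algorithm can beat polynomials.

\subsubsection{Iterative algorithms}

Our algorithms use known ideas. The first combines diagonal thresholding \cite{JL} with truncated power iteration \cite{Ma,YZ}. Decoding large coordinates first, in order to reach smaller ones, is the principle behind power allocation in sparse superposition codes \cite{JB}. The planted chain is a form of spatial coupling \cite{KRU,KMSSZ}, which has been applied to rank-one matrix estimation in \cite{BDM}. Our main contribution is the proof that polynomials cannot reproduce these effects.

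\subsection{Proof Techniques}

We first describe informally why the algorithm works. Suppose we have found the $k$ largest entries of $v$, and they have magnitude about $t$. Summing the corresponding columns of $Y$ with the right signs gives a Gaussian observation of each other entry $v_u$, with signal-to-noise ratio about $\lambda^2(k/n)t^2v_u^2$. We can find $2k$ further entries of magnitude about $t$ if $\lambda^2(k/n)t^4$ is much larger than $\log(n/k)$. This holds at every large scale when $\Pr\{|v_1|>t\}$ is much larger than $t^{-4}\log t$. The set of known entries then doubles in each round, even when the leading eigenvector of $Y$ carries no information.

For the lower bound, identify monomials in $Y$ with multigraphs. The bounds of \cite{SW,SoW} are sums over connected multigraphs containing the target vertex. In our models these sums are very large, because a multigraph can include a piece that detects the easy part of the signal.

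We instead explore each multigraph from the target vertex and are free to stop early. Theorem~\ref{thm:general} bounds the correlation by a sum over the \emph{explored} parts only. Whatever lies beyond the boundary costs nothing. In this sum an explored vertex contributes a small factor and a boundary vertex contributes a large one. So we explore one scale at a time, and stop as soon as the boundary is small relative to the explored set. This is the ball-growing argument from graph partitioning \cite{Awe}. If it never stopped, the explored set would grow exponentially with the number of scales, and the multigraph would be too large.

\subsection{Notation}

The noise matrix $W$ is symmetric, with independent entries $W_{ij}\sim\cN(0,1)$ for $i<j$ and $W_{ii}\sim\cN(0,2)$. A multigraph on $[n]$, with loops allowed, is a vector $\alpha=(\alpha_{ij})_{i\le j}$ of nonnegative integers. We write $|\alpha|=\sum\alpha_{ij}$, $\alpha!=\prod\alpha_{ij}!$ and $X^\alpha=\prod X_{ij}^{\alpha_{ij}}$. For $U\subseteq[n]$, let $\alpha_U$ consist of the edges of $\alpha$ with at least one endpoint in $U$, with their multiplicities. Let $\cG_D$ be the set of multigraphs whose edges span at most $D$ vertices; always $D\ge1$. We write $v_{(k)}$ for the $k$th largest of $|v_1|,\dots,|v_n|$. Logarithms are natural. ``With high probability'' means with probability $1-o(1)$ as $n\to\infty$.

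\section{Main Results}

Our lower bounds apply to a larger class than polynomials.

\begin{definition}
A square-integrable estimator $f(Y)$ is \emph{$D$-local} if it is a finite sum of functions, each depending only on a principal submatrix of $Y$ with at most $D$ rows, and each either square-integrable or a polynomial. Let $\MMSE^{\loc}_{\le D}$ be the infimum of $\EE(f(Y)-x)^2$ over $D$-local $f$. Let $\Corr^{\loc}_{\le D}$ be the supremum of $\EE[f(Y)x]$ over $D$-local $f$ with $\EE f^2\le1$.
\end{definition}

Optimizing the scale of $f$ gives $\MMSE^{\loc}_{\le D}=\EE[x^2]-(\Corr^{\loc}_{\le D})^2$. A monomial of degree $D$ involves at most $2D$ rows, so $\MMSE_{\le D}\ge\MMSE^{\loc}_{\le2D}$.

\subsection{Additive Gaussian Noise Model}

\begin{definition}\label{def:vertex}
In the \emph{Gaussian vertex model}, $\theta_1,\dots,\theta_n$ are independent real random variables, not necessarily identically distributed. For $i\le j$, the signal $X_{ij}$ is a bounded function of $(\theta_i,\theta_j)$ that vanishes if $\theta_i=0$ or $\theta_j=0$. We observe $Y_{ij}=X_{ij}+Z_{ij}$, where the $Z_{ij}$ are i.i.d.\ $\cN(0,1)$ and independent of $\theta$. The target $x$ is a bounded function of $\theta_1$. Put $q_u=\Pr\{\theta_u=0\}$ and $q_U=\prod_{u\in U}q_u$.
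\end{definition}

\begin{definition}
An \emph{exploration rule} assigns to each $\alpha\in\cG_D$ a set $U(\alpha)\subseteq[n]$, with $1\in U(\alpha)$ and $q_{U(\alpha)}>0$, such that for all $\alpha,\alpha'\in\cG_D$,
\begin{equation}\label{eq:rule}
\alpha'_{U(\alpha)}=\alpha_{U(\alpha)}\quad\Longrightarrow\quad U(\alpha')=U(\alpha).
\end{equation}
Its set of \emph{transcripts} is $\cB=\{\beta\in\cG_D:\beta_{U(\beta)}=\beta\}$.
\end{definition}

For example, consider a procedure that visits vertices one at a time, sees all edges at each visited vertex, and decides from what it has seen where to go next and when to stop. The set of visited vertices satisfies \eqref{eq:rule}.

\begin{theorem}\label{thm:general}
In the Gaussian vertex model, every exploration rule satisfies
\begin{equation}\label{eq:general}
(\Corr^{\loc}_{\le D})^2\le\sum_{\beta\in\cB}\frac{1}{\beta!\,q_{U(\beta)}}\;
\EE\Big[\EE\big[xX^\beta\,\big|\,(\theta_w)_{w\notin U(\beta)}\big]^2\Big].
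\end{equation}
\end{theorem}

The proof is in Section~\ref{sec:general}. If $U(\alpha)$ is the connected component of vertex $1$, then \eqref{eq:general} is a sum over connected multigraphs, as in \cite{SW,SoW}. We will need rules that stop sooner.

\subsection{Spiked Wigner Model}

\begin{definition}\label{def:wigner}
Fix a symmetric random variable $\xi$ with $\EE\xi^2=1$ and $\Pr\{\xi=0\}=0$, such that as $t\to\infty$,
\begin{equation}\label{eq:tail}
\frac{t^4\Pr\{|\xi|>t\}}{\log t}\to\infty
\qquad\text{and}\qquad
t^4\Pr\{|\xi|>t\}\le(\log t)^{1+o(1)} .
\end{equation}
Fix $\rho\in(0,1)$ and $\lambda>0$. In the \emph{spike-and-slab Wigner model} we observe \eqref{eq:wigner}, where each $v_i$ is $0$ with probability $1-\rho$ and is otherwise a copy of $\xi/\sqrt\rho$. The target is $x=v_1v_2$.
\end{definition}

For instance, $\Pr\{|\xi|>t\}$ may be proportional to $t^{-4}\log t\,\log\log t$ for large $t$.

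\begin{theorem}\label{thm:wigner}
Consider the spike-and-slab Wigner model.
\begin{enumerate}
\item[(i)] If $\lambda^2<1-\rho$ and $D\le n^{1-\varepsilon}$ for a fixed $\varepsilon\in(0,1)$, then $\MMSE^{\loc}_{\le D}=1-o(1)$. This remains true if the estimator may depend arbitrarily on the positions and values of all entries of $v$ of magnitude above $n^{\varepsilon/6}$.
\item[(ii)] For every $\lambda>0$ and $\rho\in(0,1)$, an algorithm using $O(n^2)$ arithmetic operations has mean squared error $1-\Omega(1)$.
\item[(iii)] For all $\lambda_0,\eta>0$ there is $\rho_0>0$ such that, if $\lambda\ge\lambda_0$ and $\rho\le\rho_0$, an algorithm using $O(n^2)$ arithmetic operations has mean squared error at most $\eta+o(1)$.
\end{enumerate}
\end{theorem}

Part (i) is proved in Section~\ref{sec:wigner-lower}, and parts (ii) and (iii) in Section~\ref{sec:wigner-upper}. Theorem~\ref{thm:intro1} follows by taking $\rho$ small and applying (i) with $\varepsilon/2$.

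\begin{remark}
The prior has infinite fourth moment, but this is not why polynomials fail. Local estimators can truncate the entries of $Y$, and part (i) even gives them the large entries of $v$. One may also clip the prior at $\pm n^{1/4}\log n$, which makes all moments finite. With high probability this changes no entry, so the algorithm is unaffected. The proof of (i) is also unaffected, since clipping only shrinks entries that the proof reveals.
\end{remark}

\subsubsection{Discussion and future directions}

By part (ii), the polynomial-time threshold for nontrivial estimation with these priors is $\lambda=0$. By part (i), the low-degree threshold is at least $\sqrt{1-\rho}$. We expect it to equal the spectral threshold $\lambda=1$. Our proof loses the difference through the factor $q_{U(\beta)}$ in \eqref{eq:general}.

The tail exponent $4$ is important in rank one. It is the exponent at which each round of thresholding can reach the next scale but cannot jump far beyond it. The next model needs no such balance.

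\subsection{Planted Chain}

\begin{definition}\label{def:chain}
In the \emph{planted chain problem}, each vertex independently joins one of the communities $C_1,\dots,C_L$, with probability $\rho$ each, and otherwise joins none. Let $v^{j}$ be the indicator vector of $C_j$, and let $v^0$ be the all-ones vector. We observe
\[
Y=\lambda\sum_{j=0}^{L-1}\Big(v^{j}(v^{j+1})^\top+v^{j+1}(v^{j})^\top\Big)+W .
\]
The target is $x=\One[1\in C_1\cup\dots\cup C_L]$, so that $\EE[x^2]=L\rho$.
\end{definition}

The graph with edges $\{ij:i<j,\ Y_{ij}>0\}$ is a stochastic block model with $L+1$ classes and edge probabilities $1/2+O(\lambda)$.

\begin{theorem}\label{thm:chain}
Consider the planted chain with $\lambda=n^{-a}$ and $\rho=n^{-b}$, where $a>0$ and $0<b<1$ are fixed. Suppose $L\to\infty$ and $L=n^{o(1)}$.
\begin{enumerate}
\item[(i)] If $a>1/2-b$, $D\le\lambda^{-2}$ and $\log D=o(L)$, then $\MMSE^{\loc}_{\le D}=(1-o(1))L\rho$.
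\item[(ii)] If $a<(1-b)/2$, then $L$ rounds of thresholding, using $O(n^2)$ arithmetic operations in total, recover $C_1,\dots,C_L$ exactly with high probability.
\end{enumerate}
Both parts also hold when only the graph is observed.
\end{theorem}

Part (i) is proved in Section~\ref{sec:chain-lower}, and part (ii) in Section~\ref{sec:chain-upper}.

\subsubsection{Discussion and future directions}

Already $L=\omega(\log\log n)$ communities suffice to defeat every polynomial of polylogarithmic degree. The separation holds on an open set of exponents, so it survives changing the noise level or the community sizes by small powers of $n$.

In both of our models, partial knowledge of the signal can be improved by one simple step, and the step can be repeated. The quantity $\MMSE_{\le D}$ does not measure this. A reliable criterion for hardness of estimation should presumably show that the attainable partial knowledge cannot be improved. It would be valuable to formulate such a criterion in general. Another open question is whether our lower bounds extend from squared error to the misclassification rate of thresholded polynomials.

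\section{Lower Bounds}

\subsection{Additive Gaussian Noise Model}\label{sec:general}

Let $h_\alpha$ be the orthonormal Hermite polynomials in the variables indexed by $i\le j$. We use the standard identity $\EE[h_\alpha(Y)\mid\theta]=X^\alpha/\sqrt{\alpha!}$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Assume that the sum in \eqref{eq:general} is finite. For $\beta\in\cB$ and $U=U(\beta)$, define
\[
c_\beta=\frac{\EE[xX^\beta\mid(\theta_w)_{w\notin U}]}{\sqrt{\beta!}},
\qquad
g_\beta=\frac{\One[\theta_u=0\text{ for all }u\in U]}{q_U}\;c_\beta\,h_\beta(Z).
\]
The $g_\beta$ are orthogonal because the $h_\beta(Z)$ are, and $\EE g_\beta^2=\EE[c_\beta^2]/q_U$. So $g=\sum_{\beta\in\cB}g_\beta$ converges in $L^2$, and $\EE g^2$ is the right side of \eqref{eq:general}.

Fix $\alpha\in\cG_D$ and $\beta\in\cB$, and write $h_\alpha=h_{\alpha_U}h_{\alpha-\alpha_U}$ with $U=U(\beta)$. When $\theta$ vanishes on $U$, we have $Y_{ij}=Z_{ij}$ for every pair meeting $U$. Integrating over these $Z_{ij}$ shows that $\EE[g_\beta h_\alpha(Y)]=0$ unless $\alpha_U=\beta$. If $\alpha_U=\beta$, then $X^{\alpha-\beta}$ depends only on $(\theta_w)_{w\notin U}$, and $\alpha!=\beta!\,(\alpha-\beta)!$. Hence in that case
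\[
\EE[g_\beta h_\alpha(Y)]=\frac{\EE[c_\beta X^{\alpha-\beta}]}{\sqrt{(\alpha-\beta)!}}
=\frac{\EE[xX^\alpha]}{\sqrt{\alpha!}}=\EE[x\,h_\alpha(Y)].
\]
Exactly one $\beta\in\cB$ satisfies $\alpha_{U(\beta)}=\beta$. Indeed, \eqref{eq:rule} shows that $\beta=\alpha_{U(\alpha)}$ does. It also shows that any such $\beta$ has $U(\beta)=U(\alpha)$, which determines $\beta$. Therefore $\EE[g\,h_\alpha(Y)]=\EE[x\,h_\alpha(Y)]$ for all $\alpha\in\cG_D$.

Each principal submatrix of $Y$ has finite exponential moments, so polynomials in its entries are dense among its square-integrable functions. It follows that $\EE[xf]=\EE[gf]$ for every $D$-local $f$. Now apply Cauchy--Schwarz.
\end{proof}

In both applications we first reveal some side information $\cS$, independent of the noise. Let $\Corr(\cS)$ be the value of $\Corr^{\loc}_{\le D}$ under the conditional law given $\cS$. Cauchy--Schwarz gives
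\begin{equation}\label{eq:side}
\EE[fx]^2\le\EE[f^2]\cdot\EE[\Corr(\cS)^2],
\qquad\text{and}\qquad
\Corr(\cS)^2\le\EE[x^2\mid\cS].
\end{equation}
This holds even if the $D$-local estimator $f$ depends on $\cS$.

We will sum over trees with the following lemma. In a rooted tree, $c_u$ denotes the number of children of $u$.

\begin{lemma}\label{lem:trees}
Let $H$ be a finite set containing $1$. Let $w_u(c)$ and $\hat w(c)$ be nonnegative, for $u\in H$ and integers $c\ge0$. Suppose $A\ge0$ satisfies $\sum_{u\in H}\sum_{c\ge0}w_u(c)A^c/c!\le A$. Then
\[
\sum_T\hat w(c_1)\prod_{u\in V(T)\setminus\{1\}}w_u(c_u)\le\sum_{c\ge0}\hat w(c)\frac{A^c}{c!},
\]
where $T$ ranges over trees rooted at $1$ with vertex set $V(T)\subseteq H$.
\end{lemma}

\begin{proof}
Let $A_t$ be the sum of $\prod_uw_u(c_u)$ over rooted trees in $H$ of height less than $t$, with any root. A tree is determined by its root and an unordered set of subtrees. Thus $A_0=0$ and $A_{t+1}\le\sum_u\sum_cw_u(c)A_t^c/c!$. By induction $A_t\le A$ for all $t$. The same decomposition at the root $1$ gives the claim.
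\end{proof}

\subsection{Spiked Wigner Model}\label{sec:wigner-lower}

Here we prove Theorem~\ref{thm:wigner}(i). Throughout, $n$ is sufficiently large. Note that $\lambda<1$. Set
\[
\gamma=\frac{\varepsilon}{20},\qquad R=(\log n)^{\gamma/4},\qquad m=\sqrt{\log n},\qquad
J=\Big\lfloor\frac{4\log n}{\log\log n}\Big\rfloor,\qquad t_j=n^{2\gamma}R^j\quad(0\le j\le J).
\]
Then $t_J\le n^{3\gamma}$ and $m^{J-1}>n$. Also set $t_{-1}=n^\gamma$. Integrating the upper bound in \eqref{eq:tail} gives
\begin{equation}\label{eq:energy}
\EE\big[v_1^2\,\One[|v_1|>t]\big]\le t^{-2}(\log t)^{1+o(1)}\qquad\text{as }t\to\infty .
\end{equation}

\paragraph{Side information.}
Give each vertex $u\ne2$ a \emph{level} $\ell(u)$, independently, as follows.
\begin{itemize}
\item If $0<|v_u|\le t_{-1}$, then $\ell(u)=-1$.
\item If $t_{j-1}<|v_u|\le t_j$ with $0\le j\le J$, then $\ell(u)=j$.
\item If $|v_u|>t_J$, then $\ell(u)=\infty$.
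\item If $v_u=0$, then $\ell(u)$ takes each value $0,\dots,J$ with probability $n^{-\gamma}$, and is otherwise $-1$.
\end{itemize}
Set $\ell(2)=\infty$. Let $\cS$ consist of all levels, together with the values $v_u$ at level $\infty$. Since $3\gamma<\varepsilon/6$, it includes the extra information allowed in the theorem.

Given $\cS$, the entries at finite levels are independent and symmetric, with $|v_u|\le t_{\ell(u)}$. After dividing the diagonal of $Y$ by $\sqrt2$, we have a Gaussian vertex model with $\theta=v$. Put $\sigma_u=\EE[v_u^2\mid\cS]$ and $q_u=\Pr\{v_u=0\mid\cS\}$. By \eqref{eq:tail} and \eqref{eq:energy},
\begin{equation}\label{eq:levels}
\begin{aligned}
\sigma_u&=1+o(1), & q_u&=1-\rho+o(1) &&\text{if }\ell(u)=-1,\\
\sigma_u&\le n^{-\gamma+o(1)}, & q_u&\ge1/2 &&\text{if }0\le\ell(u)\le J.
\end{aligned}
\end{equation}
Call $\cS$ \emph{typical} if $\ell(1)=-1$ and
\begin{equation}\label{eq:typical}
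\frac1n\sum_{w:\,\ell(w)>j}\sigma_w\le t_j^{-2}(\log n)^{1+\gamma/8}\qquad\text{for all }0\le j\le J.
\end{equation}

\begin{lemma}\label{lem:typical}
With high probability, $\cS$ is typical.
\end{lemma}

\begin{proof}
Clearly $\ell(1)=-1$ with high probability. Let $B_j$ be the right side of \eqref{eq:typical}, so that $B_j\ge B_J\ge n^{-6\gamma}\ge n^{-0.3}$. By \eqref{eq:energy}, the contribution of level $\infty$ to the left side has mean $o(B_J)$. By Markov's inequality it is at most $B_J/2$ with high probability. The contribution of levels $j+1,\dots,J$ has mean $o(B_j)$. Its variance is at most $1/n$, because it is an average of independent variables in $[0,1]$. So it exceeds $B_j/2$ with probability $O(n^{-0.4})$. Take a union bound over $j$.
\end{proof}

\begin{lemma}\label{lem:main}
If $\cS$ is typical, then $\Corr(\cS)^2\le n^{-2\gamma}$ for the target $v_1$.
\end{lemma}

\begin{proof}
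All expectations in this proof are conditional on $\cS$.

\emph{Step 1: the exploration rule.}
Let $H_j=\{u:\ell(u)\le j\}$ for $0\le j\le J$. Given $\alpha\in\cG_D$, let $U_j$ be the component of vertex $1$ in the subgraph of $\alpha$ induced on $H_j$. For $j<J$, let $\partial_j$ be the set of vertices of level $j+1$ adjacent to $U_j$. For a set $U$, let $N(U)$ count its vertices of nonnegative level. Stop at the first $j\in\{0,\dots,J-1\}$ for which
\begin{equation}\label{eq:stop}
|\partial_j|\le m\,N(U_j),
\end{equation}
and put $U(\alpha)=U_j$.

If \eqref{eq:stop} fails at $j$, then $N(U_{j+1})\ge|\partial_j|>mN(U_j)$. If it failed at every $j$, we would have $N(U_1)\ge1$ and then $N(U_J)\ge m^{J-1}>n$. So the rule does stop. The sets $U_i$ and $\partial_i$ for $i\le j$ are determined by the edges meeting $U_j$, so \eqref{eq:rule} holds. Also $|U(\alpha)|\le D$.

Fix $j$, and let $\Sigma_j$ be the part of the sum \eqref{eq:general} coming from transcripts that stop at $j$. We will show that $\Sigma_j=O(n^{-3\gamma})$ uniformly in $j$. This suffices because $J=n^{o(1)}$.

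\emph{Step 2: reduction to trees.}
Consider such a transcript $\beta$, with $U=U(\beta)$. Let $v'$ be obtained from $v$ by resampling the entries in $U$, let $X'$ be the corresponding signal, and put $y_u=v_uv'_u$. Then
\begin{equation}\label{eq:replica}
\EE\Big[\EE[v_1X^\beta\mid(v_w)_{w\notin U}]^2\Big]=\EE\big[y_1X^\beta(X')^\beta\big].
\end{equation}
Here $X_{uw}X'_{uw}=\lambda^2y_uy_w/n$ for $u\ne w$ and $X_{uu}X'_{uu}=\lambda^2y_u^2/(2n)$. For $w\notin U$ we have $y_w=v_w^2$. For a fixed $U$, identity \eqref{eq:replica} holds for every multigraph $\beta$, so its right side is always nonnegative.

Let $\zeta=R^{-2}$. By \eqref{eq:stop}, multiplying the term of $\beta$ by $\zeta^{|\partial_j|-mN(U)}$ can only increase it. Write $\beta=T+\beta'$, where $T$ is a spanning tree of $U$ rooted at $1$. Then $\beta!\ge\beta'!$. Every edge of $\beta'$ lies within $U$ or joins $U$ to $[n]\setminus H_j$. By nonnegativity we may sum over all multigraphs $\beta'$ with this property. Summing the exponential series for each pair of vertices gives
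\begin{equation}\label{eq:treesum}
\Sigma_j\le\sum_T\frac{\zeta^{-mN(U)}}{q_U}\Big(\frac{\lambda^2}{n}\Big)^{|U|-1}
\EE\bigg[\prod_{u\in U}y_u^{c_u+1}\cdot G\Big(\sum_{u\in U}y_u\Big)\bigg].
\end{equation}
Here $T$ ranges over trees rooted at $1$ whose vertex set $U\subseteq H_j$ has size at most $D$, and
\[
G(s)=e^{\lambda^2s^2/(2n)}\prod_{w\notin H_j}\EE\Big[1+\zeta_w\big(e^{\lambda^2sv_w^2/n}-1\big)\Big],
\qquad
\zeta_w=\begin{cases}\zeta&\text{if }\ell(w)=j+1,\\1&\text{otherwise.}\end{cases}
\]
The exponent $c_u+1$ is the degree of $u$ in $T$, except at the root, where the extra factor comes from the target. The series converge absolutely because all variables are bounded.

\emph{Step 3: bounding $G$.}
The function $G$ is entire, with nonnegative Taylor coefficients. Let $0\le s\le n^{1-7\gamma}$. If $\ell(w)=\infty$, then $v_w$ is known and the factor of $w$ equals $\exp(\lambda^2s\sigma_w/n)$. Otherwise $\lambda^2sv_w^2/n\le1$, and the factor is at most $\exp(2\zeta_ws\sigma_w/n)$. Apply \eqref{eq:typical} at $j$ and at $j+1$, and use $t_{j+1}^{-2}=\zeta t_j^{-2}$. We get
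\[
\log G(s)\le s\Big(n^{-7\gamma}+4\zeta t_j^{-2}(\log n)^{1+\gamma/8}\Big)\le\varphi s,
\qquad\text{where }\ \varphi:=5\,t_j^{-2}(\log n)^{1-3\gamma/8}.
\]
For later use,
\begin{equation}\label{eq:phi}
n^{-6\gamma}\le\varphi\le n^{-3\gamma},\qquad \varphi\,t_j^2=o(\log n),\qquad \zeta^{-m}=n^{o(1)}.
\end{equation}

\emph{Step 4: averaging over signs.}
Condition on $(|y_u|)_{u\in U}$. We can write $y_u=\epsilon_u|y_u|$ with independent uniform signs $\epsilon_u$. Put $S=\sum_{u\in U}|y_u|$, $I=\{u\in U:c_u\text{ is even}\}$ and $k=|I|$. Averaging against $\epsilon_u$ takes a symmetric finite difference of $G$ with step $|y_u|$. Doing this for each $u\in I$ gives
\[
\bigg|\EE_\epsilon\bigg[\prod_{u\in I}\epsilon_u\cdot G\Big(\sum_{u\in U}\epsilon_u|y_u|\Big)\bigg]\bigg|
\le\max_{|s|\le S}|G^{(k)}(s)|\prod_{u\in I}|y_u|
=G^{(k)}(S)\prod_{u\in I}|y_u|.
\]
We have $S+k/\varphi\le2Dn^{6\gamma}\le n^{1-7\gamma}$. The Taylor series of $G$ at $S$ has nonnegative terms, so for $k\ge1$,
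\[
G^{(k)}(S)\le k!\,(\varphi/k)^k\,G(S+k/\varphi)\le(e\varphi)^ke^{\varphi S}.
\]
The final bound also holds for $k=0$. Thus the term of $T$ in \eqref{eq:treesum} is at most $\hat w(c_1)\prod_{u\ne1}w_u(c_u)$, where $\hat w=(n/\lambda^2)w_1$ and
\[
w_u(c)=\frac{\lambda^2\kappa_u}{n}\,\EE\Big[|y_u|^{c+1}(e\varphi|y_u|)^{\One[c\text{ even}]}e^{\varphi|y_u|}\Big],
\qquad
\kappa_u=\frac{\zeta^{-m\One[\ell(u)\ge0]}}{q_u}.
\]
In this formula and below, $y_u$ is a product of two independent copies of $v_u$.

\emph{Step 5: summing over trees.}
Fix $r$ with $\lambda^2/(1-\rho)<r<1$. Put $A=e\varphi r/(1-r)$, so that $r(A+e\varphi)=A$. Using $\sinh z\le ze^z$ and $\cosh z\le e^z$ for $z\ge0$,
\begin{align*}
\sum_{c\ge0}w_u(c)\frac{A^c}{c!}
&=\frac{\lambda^2\kappa_u}{n}\,\EE\Big[|y_u|e^{\varphi|y_u|}\big(\sinh(A|y_u|)+e\varphi|y_u|\cosh(A|y_u|)\big)\Big]\\
&\le\frac{\lambda^2}{n}(A+e\varphi)\cdot\kappa_u\,\sigma_u^2\exp\big((A+\varphi)t_{\ell(u)}^2\big).
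\end{align*}
We estimate the last factor $\kappa_u\sigma_u^2\exp((A+\varphi)t_{\ell(u)}^2)$ using \eqref{eq:levels}, \eqref{eq:phi} and $A=O(\varphi)$. If $\ell(u)=-1$, the exponent is $O(n^{-\gamma})$, and the factor is $(1-\rho)^{-1}+o(1)$. If $0\le\ell(u)\le j$, the exponent is $o(\log n)$, and the factor is at most $n^{-2\gamma+o(1)}$. So the sum over $u\in H_j$ is at most $r(A+e\varphi)=A$, and Lemma~\ref{lem:trees} applies. Since $\ell(1)=-1$, it gives
\[
\Sigma_j\le\sum_{c\ge0}\hat w(c)\frac{A^c}{c!}=O(\varphi)=O(n^{-3\gamma}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wigner}(i)]
The value $v_2$ is part of $\cS$. So the conditional correlation for the target $v_1v_2$ is $|v_2|$ times that for $v_1$. By \eqref{eq:side} and Lemma~\ref{lem:main}, every $D$-local $f$, even one depending on $\cS$, satisfies
\[
\EE[fv_1v_2]^2\le\EE[f^2]\Big(n^{-2\gamma}+\EE\big[v_1^2v_2^2\,\One[\cS\text{ is not typical}]\big]\Big).
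\]
The variable $v_1^2v_2^2$ is integrable and its law does not depend on $n$. By Lemma~\ref{lem:typical}, the last expectation tends to zero.
\end{proof}

\subsection{Planted Chain}\label{sec:chain-lower}

\begin{proof}[Proof of Theorem~\ref{thm:chain}(i)]
Give each vertex of $C_j$ the level $j$. Give each vertex outside all communities an independent uniform level in $\{2,\dots,L\}$. Let $\cS$ be the list of levels $\ell(u)$, and let $\theta_u$ indicate that $u$ belongs to a community.

Given $\cS$, we have $\theta_u=1$ at level $1$. The other $\theta_u$ are independent $\mathrm{Bernoulli}(p)$, where
\[
p=\frac{(L-1)\rho}{1-\rho}\le L\rho=n^{-b+o(1)}.
\]
The term $j=0$ in Definition~\ref{def:chain} is known, so we subtract it and rescale the diagonal. This leaves a Gaussian vertex model with $x=\theta_1$ and $X_{uw}=\lambda\theta_u\theta_w\One[|\ell(u)-\ell(w)|=1]$.

Fix $0<\eta<\min\{b,\,2a+2b-1\}$. Let $J$ be the least integer with $(1+\eta)^J>D$, so that $J=o(L)$. Suppose first that $\ell(1)\ge J+2$. Given $\alpha\in\cG_D$ and $0\le j\le J$, let $U_j$ be the component of vertex $1$ in the subgraph induced on the vertices of level at least $\ell(1)-j$. Let $\partial_j$ be the set of vertices of level $\ell(1)-j-1$ adjacent to $U_j$. Stop at the first $j<J$ with $|\partial_j|\le\eta|U_j|$, and put $U(\alpha)=U_j$. Such a $j$ exists, since otherwise $|U_J|\ge(1+\eta)^J>D$. As in Lemma~\ref{lem:main}, this is an exploration rule.

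Consider a transcript $\beta$ that stops at $j$, with $|U(\beta)|=t\le D$. Its term in \eqref{eq:general} is zero unless all its edges join consecutive levels. In that case every edge leaving $U(\beta)$ ends in $\partial_j$, and the term is at most
\[
(2p^2)^t\,\frac{\lambda^{2|\beta|}}{\beta!}\le(2n^\eta p^2)^t\,n^{-|\partial_j|}\,\frac{\lambda^{2|\beta|}}{\beta!}.
\]
Write $\beta=T+\beta'$, where $T$ is a spanning tree of $U(\beta)$. There are at most $\binom{n-1}{t-1}t^{t-2}\le e^tn^{t-1}$ choices of $T$. Given $T$, the sum of $n^{-|\partial_j|}\lambda^{2|\beta'|}/\beta'!$ over $\beta'$ is at most
\[
e^{\lambda^2t^2/2}\Big(1+\frac{e^{\lambda^2t}-1}{n}\Big)^n\le e^{t/2+2},
\]
because $\lambda^2t\le1$. Summing over $j$ and $t$ gives
\[
\Corr(\cS)^2\le e^2J\sum_{t\ge1}(\lambda^2n)^{t-1}(9n^\eta p^2)^t.
\]
The ratio of this geometric series is at most $n^{\eta+1-2a-2b+o(1)}=o(1)$. Hence $\Corr(\cS)^2\le n^{\eta-2b+o(1)}=o(\rho)$.

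By \eqref{eq:side}, the event $\ell(1)\le J+1$ contributes at most $\EE[x\,\One[\ell(1)\le J+1]]=(J+1)\rho$ to $\EE[\Corr(\cS)^2]$. Thus $(\Corr^{\loc}_{\le D})^2=o(L\rho)$. A $D$-local function of the graph is a $D$-local function of $Y$, so the bound also holds for the graph.
\end{proof}

\section{Upper Bounds}

\subsection{Spiked Wigner Model}\label{sec:wigner-upper}

We use one standard estimate. If $g$ is a standard Gaussian vector of dimension at most $n$ and $1\le k\le n$, then with probability at least $1-1/n$,
\begin{equation}\label{eq:noise}
\sum_{u\in I}g_u^2\le10k\log(en/k)\qquad\text{for every set $I$ of at most $k$ coordinates.}
\end{equation}
This follows from $\Pr\{\chi_k^2\ge t\}\le2^{k/2}e^{-t/4}$ and a union bound over at most $(en/k)^k$ sets.

\subsubsection{Iterated Thresholding}

The algorithm takes a parameter $K=2^T\le n/2$. It builds disjoint sets $S_0,\dots,S_T$ with $|S_j|=2^j$, and vectors $s^j\in\{0,\pm1\}^n$ with support $S_j$.
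\begin{enumerate}
\item Let $S_0$ consist of the index of the largest diagonal entry of $Y$. Let $s^0$ be its indicator vector.
\item For $j=0,\dots,T-1$, compute the scores $z_u=2^{-j/2}(Ys^j)_u$ of the \emph{unused} vertices $u\notin S_0\cup\dots\cup S_j$. Let $S_{j+1}$ consist of the $2^{j+1}$ unused vertices with the largest $|z_u|$. Set $s^{j+1}_u=\mathrm{sign}(z_u)$ for $u\in S_{j+1}$.
\end{enumerate}
Each entry $Y_{uw}$ with $u\le w$ is read at most once, so the total cost is $O(n^2)$.

\begin{proposition}\label{prop:alg}
Let $Y$ be as in \eqref{eq:wigner} for a fixed vector $v$, and suppose that
\begin{equation}\label{eq:profile}
\lambda^2k\,v_{(k)}^4\ge10^4\,n\log(en/k)\qquad\text{for all }1\le k\le2K.
\end{equation}
Then $|\langle s^T,v\rangle|\ge Kv_{(2K)}/2$ with probability $1-O(n^{-1}\log n)$.
\end{proposition}

\begin{proof}
With probability $1-O(1/n)$, all $|W_{uu}|$ are at most $3\sqrt{\log n}$. By \eqref{eq:profile} we have $\lambda v_{(1)}^2/\sqrt n\ge100\sqrt{\log n}$. So the vertex in $S_0$ has $|v_u|\ge v_{(1)}/2$. Replacing $v$ by $-v$ does not change $Y$, so we may assume that this entry is positive. We prove by induction that $\langle s^j,v\rangle\ge kv_{(2k)}/2$, where $k=2^j$.

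Suppose this holds for some $j<T$, and put $t=v_{(4k)}$. The entries between $S_j$ and the unused vertices have not been read. Conditionally on all earlier steps, therefore,
\[
z_u=\mu v_u+g_u,\qquad \mu=\frac{\lambda\langle s^j,v\rangle}{\sqrt{kn}}\ge\frac{\lambda t}{2}\sqrt{\frac kn},
\]
with i.i.d.\ standard Gaussian $g_u$. By \eqref{eq:noise}, with probability at least $1-1/n$ the average of $|g_u|$ over any $2k$ unused vertices is at most $\Gamma=\sqrt{10\log(en/(2k))}$.

Fewer than $2k$ vertices have been used, so at least $2k$ unused vertices have $|v_u|\ge t$. Their average $|z_u|$ is at least $\mu t-\Gamma$, and hence so is the average over $S_{j+1}$. The average over $S_{j+1}$ is also at most $\mu\langle s^{j+1},v\rangle/(2k)+\Gamma$. Thus
\[
\frac{\langle s^{j+1},v\rangle}{2k}\ge t-\frac{2\Gamma}{\mu}.
\]
Applying \eqref{eq:profile} at $4k$ gives $\mu^2t^2\ge625\log(en/(4k))\ge16\Gamma^2$. So the right side is at least $t/2$, which completes the induction.
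\end{proof}

\subsubsection{The Spike-and-Slab Prior}

For $0<s<1$, define
\[
Q(s)=\sup\{t:\Pr\{|\xi|\ge t\}\ge s\},\qquad \omega(s)=\frac{sQ(s)^4}{\log(e/s)}.
\]
Then $Q(s)>0$ and $\Pr\{|\xi|\ge Q(s)\}\ge s$. For any constant $M$, the first condition in \eqref{eq:tail} shows that $t=(M\log(e/s)/s)^{1/4}$ satisfies $\Pr\{|\xi|>t\}\ge s$ when $s$ is small. Hence $\omega(s)\to\infty$ as $s\to0$. In particular, $\inf_{s\le1/2}\omega(s)>0$.

\begin{lemma}\label{lem:profile}
Fix $\delta\in(0,1/8]$ such that $\omega(s)\ge2\cdot10^4\lambda^{-2}\rho\log(2e/\rho)$ for all $s\le4\delta$. Let $K$ be the largest power of two that is at most $\delta\rho n$. Then with high probability \eqref{eq:profile} holds and $v_{(2K)}\ge Q(4\delta)/\sqrt\rho$.
\end{lemma}

\begin{proof}
Let $M\ge2$, and suppose $s=Mk/(\rho n)<1$. The number of entries with $|v_u|\ge Q(s)/\sqrt\rho$ is binomial with mean at least $Mk$. By the Chernoff bound, $v_{(k)}\ge Q(s)/\sqrt\rho$ except with probability $e^{-Mk/8}$. In that case,
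\[
\lambda^2kv_{(k)}^4\ge\frac{\lambda^2\omega(s)}{M\rho}\,n\log(e/s),
\qquad\text{while}\qquad
\log(en/k)\le\log(e/s)\log(eM/\rho).
\]
So \eqref{eq:profile} holds at $k$ provided that $\omega(s)\ge10^4\lambda^{-2}M\rho\log(eM/\rho)$.

By hypothesis, we may use $M=2$ for every $k\le2K$. The total failure probability over $k>k_0$ is then $O(e^{-k_0/4})$, and the case $k=2K$ gives the bound on $v_{(2K)}$. For each fixed $k$ we may use an arbitrarily large constant $M$, because $s\to0$. So each $k\le k_0$ fails with probability $o(1)$. Finally let $k_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wigner}(ii) and (iii)]
Suppose a permutation-equivariant algorithm outputs $\hat v$ with $\|\hat v\|^2=n$, and that $\langle\hat v,v\rangle^2\ge cn^2$ with high probability for a constant $c>0$. We have $\EE\sum_i\hat v_i^2v_i^2\le n\,\EE\max_iv_i^2=o(n^2)$. Averaging over all pairs $i\ne j$ therefore gives
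\[
\EE(c\,\hat v_1\hat v_2-v_1v_2)^2\le c^2-2c^2+1+o(1)=1-c^2+o(1).
\]
Our algorithms are equivariant, since ties have probability zero. So it suffices to obtain some $c>0$ for (ii), and $c$ arbitrarily close to $1$ for (iii).

For $\delta$ and $K$ as in Lemma~\ref{lem:profile}, Proposition~\ref{prop:alg} shows that with high probability
\begin{equation}\label{eq:overlap}
\frac{\langle s^T,v\rangle^2}{Kn}\ge\frac{Kv_{(2K)}^2}{4n}\ge c_\delta:=\frac{\delta\,Q(4\delta)^2}{8}>0.
\end{equation}
For any $\lambda$ and $\rho$, the hypothesis of the lemma holds when $\delta$ is small. Taking $\hat v=\sqrt{n/K}\,s^T$ proves (ii).

For (iii), note that the hypothesis holds for every $\delta\le1/8$ and $\lambda\ge\lambda_0$ once $\rho$ is small. Compute one more round of scores $z_u=K^{-1/2}(Ys^T)_u$ on the unused vertices. As before, $z=\mu\tilde v+g$, where $\tilde v$ is $v$ with the used entries set to zero and $g$ is fresh Gaussian noise on the unused vertices. By \eqref{eq:overlap}, $\mu^2\ge\lambda_0^2c_\delta$.

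Let $\hat z$ keep the $d=\lceil2\rho n\rceil$ entries of $z$ of largest magnitude. With high probability $\tilde v$ has at most $d$ nonzero entries. Let $I$ be the union of the supports of $\hat z$ and $\tilde v$. Then $\hat z$ is a best $d$-sparse approximation of $z_I$, so $\|\hat z-z_I\|\le\|\mu\tilde v-z_I\|=\|g_I\|$. Thus $\|\hat z-\mu\tilde v\|\le2\|g_I\|$. By \eqref{eq:noise}, with high probability
\[
\frac1n\|\hat z/\mu-\tilde v\|^2=O\Big(\frac{\rho\log(1/\rho)}{\lambda_0^2c_\delta}\Big).
\]
Fewer than $2\delta\rho n$ vertices are used. Separating those with $|v_u|>\delta^{-1/4}\rho^{-1/2}$ and applying the law of large numbers gives, with high probability,
\[
\frac1n\|v-\tilde v\|^2\le2\sqrt\delta+\EE\big[\xi^2\,\One[|\xi|>\delta^{-1/4}]\big]+o(1).
\]
Choose $\delta$ small and then $\rho_0$ small. This makes $\|\hat z/\mu-v\|^2/n$ as small as we wish, while $\|v\|^2/n\to1$ in probability. So $\hat v=\sqrt n\,\hat z/\|\hat z\|$ achieves $c$ as close to $1$ as we wish.
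\end{proof}

\subsection{Planted Chain}\label{sec:chain-upper}

\begin{proof}[Proof of Theorem~\ref{thm:chain}(ii)]
Put $C_0=[n]$. For $0\le j<L$, let $z_{u,j}$ be the average of $Y_{uw}$ over $w\in C_j\setminus\{u\}$. These averages are defined using the true communities. With high probability $|C_j|=(1+o(1))\rho n$ for all $j\ge1$. Condition on such communities. Since $\lambda^2\rho n=n^{\Omega(1)}$, a Gaussian tail bound shows that with high probability all $nL$ averages are within $\lambda/4$ of their means.

The mean of $z_{u,0}$ is $\lambda\One[u\in C_1]+o(\lambda)$. So thresholding at $\lambda/2$ finds $C_1$. Suppose $C_1,\dots,C_j$ have been found. For each vertex $u$ outside them we can compute $z_{u,j}$, and the mean of $z_{u,j}-\lambda\One[j=1]$ is $\lambda\One[u\in C_{j+1}]$. So thresholding this quantity at $\lambda/2$ finds $C_{j+1}$. Each entry of $Y$ is read $O(1)$ times.

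If only the graph is observed, replace $Y_{uw}$ by $\sqrt{2\pi}\,(\One[Y_{uw}>0]-1/2)$. Given the communities, these variables are independent and bounded, and their means differ from those of $Y_{uw}$ by $O(\lambda^3)$. The same argument applies with Hoeffding's inequality.
\end{proof}

\end{document}
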